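# Exact matrix completion at the counting bound, for every condition number

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $n\times n$ matrix of rank $r\ll n$ has about $2nr$ degrees of freedom. We show that, if its singular vectors are random, $(2+\varepsilon)nr+O_\varepsilon(n\log n)$ random entries suffice to recover it in polynomial time. The singular values are arbitrary and unknown, and $r\le\sqrt{n/\log n}$. For $\log n\ll r\le\sqrt{n/\log n}$, the computational and information-theoretic thresholds therefore coincide, including the leading constant.

## 1. Introduction

Let $M=U\Sigma V^T$, where $U,V\in\mathbb R^{n\times r}$ are independent and uniformly distributed among matrices with orthonormal columns. The matrix $\Sigma=\operatorname{diag}(\sigma_1\ge\dots\ge\sigma_r\ge0)\ne0$ is deterministic and unknown. This is the random orthogonal model of Candès and Recht [6]. Each entry is observed independently with probability $p$, and $\Omega$ is the observed set.

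**Previous results.** Kümmerle and Mayrink Verdun [14] found experimentally that their algorithm MatrixIRLS completes very ill-conditioned random matrices from 1.5 to 2 times the number $r(2n-r)$ of degrees of freedom; see also [3]. Their theorem is local and needs order $nr\log n$ entries. For Gaussian factors, Kabashima et al. [12] predicted non-rigorously that message passing succeeds down to the counting bound.

Rigorous global guarantees are far from this bound. For $\mu$-incoherent matrices, the sample size sufficient for nuclear norm minimization was reduced to $O(\mu nr\log^2n)$ by Chen [8] and to $O(\mu nr\log n\log(2\mu r))$ by Ding and Chen [9]. Hariri [10] and Yan et al. [20] recently obtained $O(\mu nr\log n)$, which is optimal for worst-case incoherent matrices [7]. Cai, Lu and You [5] give a fast nonconvex method using $O(\mu nr\log n\log(2\mu r\kappa))$ entries, where $\kappa=\sigma_1/\sigma_r$.

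In the random model with $r\ge\log n$, these results give $O(nr\log n)$, the best bound I know for exact recovery in our range of ranks. From $O(nr)$ entries, approximate recovery was known [13].

**The new result** removes the logarithm and attains the optimal constant.

**Theorem 1.** For every $\varepsilon\in(0,1)$ there are a constant $C_\varepsilon$ and a randomized algorithm with the following property. Suppose that
$$n\ge C_\varepsilon,\qquad C_\varepsilon\log n\le r\le\sqrt{n/\log n},\qquad pn^2\ge(2+\varepsilon)nr .$$
Given $r$, $p$ and the observed entries, the algorithm produces $X_1,X_2,\dots$ such that, with probability at least $1-\varepsilon$,
$$\|X_t-M\|_F\le2^{-t}\|M\|_F\quad\text{for all }t\ge1 .$$
Computing $X_t$ takes $C_\varepsilon(nt)^C$ operations, where $C$ is absolute. None of the constants depends on $\Sigma$.

Padding $\Sigma$ with zeros covers smaller ranks and gives the bound in the abstract. Conditioning on the singular values covers products of two independent Gaussian matrices.

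**The constant 2 is optimal.** If $\sigma_r>0$, then $M$ is uniform on a real-analytic manifold of dimension at least $2r(n-r)$. Suppose $|\Omega|$ is smaller than this. Off a null set, the observation map has locally constant rank below the dimension. By the constant rank theorem and Fubini, any measurable set on which it is injective is null. Hence, if $r=o(n)$ and $pn^2\le(2-\varepsilon)nr$, every estimator fails with probability tending to one.

**Scope.** The algorithm is not practical: it uses semidefinite programming, and $C_\varepsilon$ is very large. I do not prove global convergence of MatrixIRLS itself, and ranks above $\sqrt{n/\log n}$ are not covered.

**Method.** The main step (Section 5) is a boosting theorem. Given *any* suitably regular estimator using $\alpha nr$ entries, it multiplies the squared error by about $2/\alpha$, at an arbitrarily small relative cost in additional entries.

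Boosting can be afforded only a bounded number of times, whereas $\Sigma$ may span arbitrarily many scales. However, only boundedly many scales carry a substantial fraction of the singular values. At all other scales, convex programs halve the error without new entries (Sections 3 and 4).

Several ideas come from earlier work:

- Boosting draws on the cavity method [12], self-avoiding-walk estimators [11, 15] and the spiked-matrix overlap formula [4].
- Optimal shrinkage was used in message passing for Gaussian measurements in [17], and averages over distinct labels appear in [20].
- Section 3 uses the sum-of-squares norm of [2] and an expansion argument in the spirit of [19].

## 2. Preliminaries

It suffices to treat an arbitrary sequence of instances with $n\to\infty$, $r/\log n\to\infty$ and $r^2\log n\le n$. We construct an algorithm, with parameters depending only on $\varepsilon$, that fails with probability at most $\varepsilon/2+o(1)$. "Whp" means with probability $1-o(1)$. The letters $C,c$ denote positive absolute constants.

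**Samples.** A *sample of rate* $\alpha$ is a Bernoulli$(\alpha r/n)$ set of observed positions, independent of $(U,V)$. Rates are constants in $(0,3]$. Using private randomness, one can draw from such a sample independent subsamples whose rates sum to at most $\alpha$.

We write $\omega$ for the indicator matrix of $\Omega$, and $\Omega_i,\Omega^j$ for the observed indices in row $i$ and column $j$. Coordinate projection onto $S$ is $P_S$. The rows of $U,V$ are $u_i,v_j$.

**Norms.** The Euclidean, operator and nuclear norms are $|\cdot|$, $\|\cdot\|$ and $\|\cdot\|_*$. Put
$$q=4/3,\qquad\rho=\sqrt r/n .$$
For $z\in\mathbb R^n$, $E\in\mathbb R^{n\times n}$ and $b\in\mathbb R^{n\times r}$, define
$$\|z\|_s=(\operatorname{avg}_i|z_i|^s)^{1/s},\quad [E]_s=\rho^{-1}(\operatorname{avg}_{ij}|E_{ij}|^s)^{1/s},\quad [b]_s=\sqrt{n/r}\,(\operatorname{avg}_i|b_i|^s)^{1/s}.$$
Thus $[\,\cdot\,]_2=\|\cdot\|_F/\sqrt r$. Also put $[E]_\Omega=r^{-3/2}\sum_{ij\in\Omega}|E_{ij}|$. The map $\operatorname{clip}_h$ truncates entries to $[-h\rho,h\rho]$, so
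$$[E-\operatorname{clip}_hE]_2\le[E]_4^2/h.\tag{1}$$

**Cited bounds.** Besides standard concentration, symmetrization and contraction inequalities, we use two results.

- **Bandeira–van Handel [1].** Let $N$ have dimension $O(n)$ and independent centered entries, possibly subject to symmetry. If the entries are $O(r^{-1/2})$ and all row and column variance sums are at most $\sigma^2$, then $\|N\|\le C\sigma+o(1)$ whp. If $g$ is standard Gaussian and a fixed $\omega$ has degrees at most $d$, then $\mathbb E\|g\circ\omega\|\le C\sqrt{d+\log n}$.
- **Seginer [18].** For a $k\times k$ matrix with i.i.d. centered entries and $1\le s\le2\log k$, the $L^s$ norm of its operator norm is at most $C$ times that of its largest row or column length.

**Lemma 2.** Whp the following hold, also with rows and columns exchanged.

(a) $|u_i|^2\le2r/n$ for all $i$.

(b) $\sum_i(u_i^TFu_i-\operatorname{tr}F/n)^2\le C\|F\|_F^2/n$ for all $F\in\mathbb R^{r\times r}$.

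(c) For a given deterministic $G$ with $\|G\|\le1$, the entries of $UGV^T$ and the off-diagonal entries of $UGU^T$ are uniformly $o(r/n)$.

(d) A sample of rate $\alpha$ has all degrees $(1+o(1))\alpha r$, and $\|\omega-\mathbb E\omega\|\le C\sqrt r$. Moreover $\max_i\|P_{\Omega_i}V\|\le C\sqrt{r/n}$, and this last bound fails with probability $O(n^{-10})$.

(e) If $\alpha\ge2$, then $\sigma_r(P_JV)\ge c\sqrt{r/n}$ for all $i$ and all $J\subseteq\Omega_i$ with $|\Omega_i\setminus J|\le cr$.

*Proof.* Write $U=Z(Z^TZ)^{-1/2}$, where $Z$ has standard Gaussian rows $z_i$. Then $\|Z^TZ/n-I\|=o(1)$, and similarly for $V$. The singular values of an $m\times r$ Gaussian matrix lie in $\sqrt m\pm(\sqrt r+t)$, except with probability $2e^{-t^2/2}$. Chernoff bounds, [1] and union bounds now give (a), (d) and (e). In (e) there are only $ne^{Cc\log(1/c)r}$ sets.

For (b), apply the matrix Chernoff bound to the vectors $z_iz_i^T-I$, truncated to $|z_i|^2\le2r$. It gives
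$$\sum_i(z_i^TF'z_i-\operatorname{tr}F')^2\le C(n+r^2\log n)\|F'\|_F^2\quad\text{for all }F'.$$
Substitute $F'=(Z^TZ)^{-1/2}F(Z^TZ)^{-1/2}$. Centering at the mean $\operatorname{tr}F/n$ can only decrease the sum.

For (c), truncate the rows to length $\sqrt{2r/n}$. Each entry in question is then $C\sqrt{r/n}$-Lipschitz in $U$, and is centered by sign symmetry. Concentration on the Stiefel manifold bounds all of them by $C\sqrt{r\log n}/n$. ∎

**A computable norm.** For a matrix $A$ with $n$ rows $A_i$, define, following [2],
$$\nu(A)^4=n\sup_{\tilde{\mathbb E}}\tilde{\mathbb E}\sum_i\langle A_i,x\rangle^4 .$$
Here $\tilde{\mathbb E}$ ranges over linear functionals on quartic forms in $x$ that are nonnegative on squares and satisfy $\tilde{\mathbb E}|x|^4\le1$. This is a semidefinite program of polynomial size. The function $\nu^4$ is convex, because $a\mapsto\tilde{\mathbb E}\langle a,x\rangle^4$ has a positive semidefinite Hessian.

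Directly from the definition, $\|Ax\|_4\le\nu(A)|x|/\sqrt n$, $\|A\|\le\nu(A)$ and $\nu(AB)\le\nu(A)\|B\|$. The difference of the two sides of Lemma 2(b) is a sum of squares of linear forms in $F$. Substituting $F=xx^T$ shows that $\nu(U),\nu(V)\le C$.

If $\nu(F)\le C$, Hölder's inequality gives
$$\|P_SF\|\le C(|S|/n)^{1/4},\qquad[Fa^T]_s\le C[a]_s\quad(1\le s\le4).\tag{2}$$
A symmetric $A$ with $\nu(A)\le C$ is bounded from $\|\cdot\|_2$ to $\|\cdot\|_4$ and, by duality, from $\|\cdot\|_q$ to $\|\cdot\|_2$. For two such matrices $A,B$, Minkowski's inequality gives
$$[Ab]_2\le C[b]_q,\qquad[A^2EB^2]_4\le C[E]_q.\tag{3}$$

**Computation.** We count real arithmetic operations and treat the SVD as a polynomial-time primitive. Our convex programs have polynomial-time weak separation oracles and constant-factor slack. In the computation of $X_t$, each program that we show to be feasible has inner and outer radii within a factor $2^{O(t)}n^{O(1)}$. The ellipsoid method therefore solves it in $(nt)^C$ operations.

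## 3. Regularizing an arbitrary estimate

The next lemma converts an $\ell_q$ error into a Frobenius error, apart from a negligible set of rows and columns. Its input may depend arbitrarily on the sample.

**Lemma 3.** There is an absolute constant $C_0$ such that whp a sample of rate $\alpha\ge2$ has the following property. From every $X$ with $[M-X]_q\le1$ one can compute $X^\sharp$ for which some $M^\circ=U^\circ\Sigma V^{\circ T}$ satisfies $[M^\circ-X^\sharp]_2\le C_0$ and, uniformly in $X$,
$$\|U^\circ-U\|+\|V^\circ-V\|+[M-M^\circ]_q+[M-M^\circ]_\Omega=o(1).$$

*Proof.* Put $E=M-X$. For a matrix $Z$ let $\{Z\}=\|y\|_q$, where $y_j^2=r^{-1}\sum_{i\in\Omega^j}(Z_{ij}/\rho)^2$. Find a symmetric $A$ with
$$\nu(A)\le C_1,\qquad\max_j\nu(AP_{\Omega^j})\le C_1\sqrt{r/n},\qquad\{M-AX\}\le C_1.\tag{4}$$
These convex constraints involve only observed entries.

By duality, $|P_{\Omega^j}Az|\le\sqrt n\,\nu(AP_{\Omega^j})\|z\|_q$. Hence
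$$\{AE\}\le\sqrt{n/r}\,\max_j\nu(AP_{\Omega^j})\,[E]_q .$$
So $A=UU^T$, for which $M-AX=AE$, is feasible with slack when $C_1$ is large. For any feasible $A$, the matrix $b=(I-A)U\Sigma$ satisfies $\{bV^T\}\le C$, since $M-AX=bV^T+AE$.

*Structure of $b$.* Let $x_i=\sqrt{n/r}\,|b_i|$, and let $y$ be the vector associated with $bV^T$, so that $\|y\|_q\le C$. Put $J_t=\{j:y_j>t\}$. Let $S_t$ be the set of rows with more than $cr$ observed entries in $J_t$, with $c$ as in Lemma 2(e).

If $t$ is at least a large constant $t_0$, then $(\alpha r/n)|J_t|\le cr/2$. Applying $\omega-\mathbb E\omega$ to the indicator of $J_t$ gives $|S_t|\le C|J_t|/r$. Lemma 2(e) gives
$$\sum_{i\notin S_t}x_i^2\le C\sum_{y_j\le t}y_j^2 .$$
Thus $S=S_{t_0}$ has size $o(n)$ and $[P_{S^c}b]_2\le C$.

Set $t_k=2^kt_0$. Apply Hölder's inequality on each $S_{t_k}\setminus S_{t_{k+1}}$, and then in $k$:
$$\sum_{i\in S}x_i^q\le C\Big(\sum_kt_k^{4/3}|S_{t_k}|\Big)^{1/3}\Big(\sum_kt_k^{-2/3}\sum_{y_j\le2t_k}y_j^2\Big)^{2/3}\le C(n/r)^{1/3}n^{2/3}.$$
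So $[P_Sb]_q=o(1)$. By (3), the matrix $\bar b=(I-A^2)U\Sigma=b+Ab$ also satisfies
$$[P_{S^c}\bar b]_2\le C,\qquad[P_S\bar b]_q=o(1).\tag{5}$$

*The output.* The transposed program gives $B$, $\bar a=(I-B^2)V\Sigma$ and a set $S'$ with the same properties. Output $X^\sharp=A^2XB^2$.

Let $U^\circ$ equal $A^2U$ on the rows in $S$ and $U$ elsewhere, and define $V^\circ$ likewise. By (2), $\|U^\circ-U\|+\|V^\circ-V\|=o(1)$. We have
$$M^\circ-X^\sharp=P_{S^c}\bar b\,V^{\circ T}+A^2U(P_{S'^c}\bar a)^T+A^2EB^2,$$
$$M-M^\circ=P_S\bar b\,V^T+U^\circ(P_{S'}\bar a)^T.$$
The bounds in $[\,\cdot\,]_2$ and $[\,\cdot\,]_q$ follow from (2), (3) and (5).

Finally, $\|P_{\Omega_i}V\|$ and $\|P_{\Omega^j}U^\circ\|$ are at most $C\sqrt{r/n}$, by Lemma 2(d) and (4). Cauchy–Schwarz in each row or column gives $[M-M^\circ]_\Omega\le C[P_S\bar b]_1+C[P_{S'}\bar a]_1=o(1)$. ∎

A subscript $\mathcal I\times\mathcal J$ will mean that entries outside this rectangle are set to zero.

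**Lemma 4.** Fix $\eta\in(0,1)$. Given $X^\sharp$ as above and a fresh sample of any positive rate, one can whp find sets $\mathcal I,\mathcal J$ of size at least $(1-\eta)n$ with
$$[(M-X^\sharp)_{\mathcal I\times\mathcal J}]_2\le C,\qquad[(M-X^\sharp)_{\mathcal I\times\mathcal J}]_4\le C/\eta .$$

*Proof.* Write $M-X^\sharp=\bar bV^T+F$, where $F=A^2(M-XB^2)$. Put $x_i=\sqrt{n/r}\,|\bar b_i|$ and $f_i=\|F_i\|_q/\rho$. Since $[M-XB^2]_q\le C$, Minkowski's inequality gives $\|f\|_4\le C$. By Paley–Zygmund and $\nu(V)\le C$, there is an absolute $c_1>0$ such that $|\langle\bar b_i,v_j\rangle|\ge x_i\rho/2$ for at least $4c_1n$ indices $j$.

For each row, use the fresh sample to estimate the fraction of entries of $M-X^\sharp$ exceeding $h\rho$ in absolute value. Whp all estimates have error $o(1)$. Keep the row if its estimate is at most $c_1$. Markov's inequality shows that at most $Cn/h$ rows are dropped; take $h=C/\eta$.

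At most $c_1n$ entries of $F_i$ exceed $Cf_i\rho$. Every kept row therefore has $x_i\le2h+Cf_i$, and so $[P_{\mathcal I}\bar b]_4\le Ch$. Since $|S|=o(n)$, (5) now gives $[P_{\mathcal I}\bar b]_2\le C$. Treat the columns in the same way, and apply (2) and (3) to
$$M-X^\sharp=\bar bV^T+A^2U\bar a^T+A^2EB^2.\qquad∎$$

## 4. Halving the error at all but boundedly many scales

Let $T=\{bV^T+Ua^T\}$ be the tangent space, with orthogonal projector $P_T$. By Lemma 2(d),
$$P_TP_\Omega P_T\preceq C(r/n)P_T.\tag{6}$$

**Lemma 5.** Fix $\alpha>2$ and $t>0$, and let $p=\alpha r/n$. Whp the operator $p^{-1}P_TP_\Omega P_T$ on $T$ has at most $C_\alpha tnr$ eigenvalues below $t/2$.

*Proof.* Fix $U,V$ satisfying Lemma 2(a,b). Give $\mathbb R^{2nr}$ one block of size $r$ for each row and each column of $M$. For $e=(i,j)$, let $z_{e,i}$ have $v_j/\sqrt p$ in block $i$, and let $z_{e,j}$ have $u_i/\sqrt p$ in block $j$. Put
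$$z_e=z_{e,i}+z_{e,j},\quad\mathcal S=\sum_{e\in\Omega}z_ez_e^T,\quad G=(\mathcal S+t)^{-1},\quad\gamma_x=\frac{\operatorname{tr}G_{xx}}{\alpha r}.$$
The map $(b,a)\mapsto bV^T+Ua^T$ is onto $T$ and has norm at most $\sqrt2$. It therefore suffices to count eigenvalues of $\mathcal S$ below $t$.

Multiply $\operatorname{tr}(\mathcal SG)_{xx}\le r$ by $\gamma_x$, sum over $x$, and take expectations:
$$r\,\mathbb E\sum_x\gamma_x\ge\sum_e\mathbb E\,\omega_e(\gamma_iz_{e,i}+\gamma_jz_{e,j})^TGz_e=p\sum_e\Big(\mathbb E\frac{(\gamma_iz_{e,i}+\gamma_jz_{e,j})^TGz_e}{1+z_e^TGz_e}+o(1)\Big).$$
The equality is the Sherman–Morrison formula. Here all terms are bounded, inserting $e$ changes each $\gamma_x$ by $O(1/r)$, and $e$ is absent with probability $1-o(1)$.

By Lemma 2(b), the mean square over $j$ of $z_{e,i}^TGz_{e,i}-\gamma_i$ is $O(1/r)$, and likewise for $\gamma_j$. The mean square over $e$ of $z_{e,i}^TGz_{e,j}$ is $O(\|G\|_F^2/n^2)=o(1)$. With $s=\mathbb E\operatorname{avg}_{ij}(\gamma_i+\gamma_j)$, we obtain
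$$\frac s\alpha\ge\mathbb E\operatorname{avg}_{ij}\frac{\gamma_i^2+\gamma_j^2}{1+\gamma_i+\gamma_j}-o(1)\ge\frac{s-1}2-o(1).$$
Hence $s\le\alpha/(\alpha-2)+o(1)$.

The number of eigenvalues below $t$ is at most $2t\operatorname{tr}G$, so its mean is at most $2t\alpha rns$. Changing one entry of $\omega$ changes this number by at most one. By Efron–Stein its variance is at most $pn^2$. ∎

**Lemma 6.** For $\alpha>2$ there is $\delta>0$ such that whp a sample of rate $\alpha$ has the following property. Every $D$ with
$$[D]_2\le3C_0,\qquad\|P_{T^\perp}D\|_*\le\delta r,\qquad[D]_\Omega\le\delta$$
satisfies $[D]_q\le1/4$.

*Proof.* Draw independent subsamples $\Omega_1,\Omega_2$ of rates $\alpha_1>2$ and $\alpha_2>0$, with probabilities $p_1,p_2$. Let $\mathcal D$ be the class defined by the hypotheses with $\Omega_1$ in place of $\Omega$. Condition on typical $U,V,\Omega_1$, and put
$$\Delta=\sup_{D\in\mathcal D}\sum_e(p_2-\omega_{2,e})\min(|D_e|,\rho).$$
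In this proof constants may depend on $\alpha$. Let $g$ be a standard Gaussian matrix. Symmetrization, contraction and [1] give
$$\mathbb E\Delta\le C\,\mathbb E\sup_{\mathcal D}\langle g\circ\omega_2,P_TD\rangle+C\delta r^{3/2}.$$

By (6) and Lemma 5, there is a projector $P_0$ of rank at most $Ctnr$ with
$$P_TP_{\Omega_2}P_T\preceq C(r/n)P_0+(C/t)P_TP_{\Omega_1}P_T .$$
The event on which (6) fails for $\Omega_2$ contributes negligibly, by the probability bound in Lemma 2(d). Expected suprema of linear functionals of a Gaussian vector increase with its covariance. Therefore
$$\mathbb E\sup_{\mathcal D}\langle g\circ\omega_2,P_TD\rangle\le C\sqrt t\,r^{3/2}+Ct^{-1/2}\,\mathbb E\sup_{\mathcal D}\langle g\circ\omega_1,P_TD\rangle .$$

For $h\ge1$, split $g=g'+g''$ entrywise, with $g'=g1_{|g|\le h}$. The last inner product equals
$$\langle g'\circ\omega_1,D\rangle-\langle g'\circ\omega_1,P_{T^\perp}D\rangle+\langle g''\circ\omega_1,P_TD\rangle .$$
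The three expected suprema are at most $h\delta r^{3/2}$, $C\delta r^{3/2}$ and $Cr^{3/2}/h$. These bounds use the definition of $\mathcal D$, [1] and (6), respectively.

Choosing $t$, then $h$, then $\delta$ makes $\mathbb E\Delta/r^{3/2}$ as small as we wish. Also $\operatorname{Var}\Delta\le p_2n^2\rho^2=o(1)$. So for any fixed $\zeta>0$ we can arrange that whp every $D$ in the statement has
$$\operatorname{avg}_e\min(|D_e|/\rho,1)\le(\delta+\Delta/r^{3/2})/\alpha_2\le\zeta .$$
Hölder's inequality gives $[D]_q^q\le\zeta+(3C_0)^q\zeta^{1/3}$, which is small enough for small $\zeta$. ∎

Fix $\alpha_0=2+\varepsilon/2$ and its constant $\delta$ from Lemma 6. Put $\lambda=20C_0^2/\delta$ and $\lambda'=8(\lambda+C_0)^2/\delta$. Call a scale $\tau\in2^{\mathbb Z}$ *heavy* if
$$\sum_{k:\ \sigma_k\le2\lambda'\tau}\sigma_k/\tau>\delta r/16 .$$
Summed over all scales, the left side is at most $4\lambda'r$. Hence **there are at most $H=\lceil64\lambda'/\delta\rceil$ heavy scales, whatever $\Sigma$ is.**

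**Proposition 7 (light step).** There is a polynomial-time procedure for which whp a sample of rate $\alpha_0$ has the following property. For every scale $\tau$ and every $X$ with $[M-X]_q\le\tau$, the procedure either returns $Z$ with $[M-Z]_q\le\tau/2$ or halts. It halts only if $\tau$ is heavy.

*Proof.* The events in Lemmas 3 and 6 do not depend on the scale, so take $\tau=1$. Compute $X^\sharp$. Let $P,Q$ project onto its left and right singular vectors with singular values above $\lambda$. Search for $Z$ with
$$[Z-X^\sharp]_2\le2C_0,\qquad\|P^\perp ZQ^\perp\|_*\le\delta r/2,\qquad[Z-M]_\Omega\le\delta/2,$$
and halt if none is found.

*Any feasible $Z$ is accurate.* Put $D=Z-M^\circ$. Then $[D]_2\le3C_0$ and $[D]_\Omega\le\delta$. Let $P_\circ,Q_\circ$ project onto the column spaces of $U^\circ,V^\circ$. Then
$$\|P_\circ^\perp P\|_F\le\|P_\circ^\perp X^\sharp\|_F/\lambda\le C_0\sqrt r/\lambda,$$
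and likewise for $QQ_\circ^\perp$. Use
$$Z=PZ+P^\perp(Z-X^\sharp)Q+P^\perp ZQ^\perp$$
and $ZQ_\circ^\perp=DQ_\circ^\perp$ to get
$$\|P_\circ^\perp DQ_\circ^\perp\|_*\le5C_0^2r/\lambda+\delta r/2=3\delta r/4 .$$
Replacing $U^\circ,V^\circ$ by $U,V$ changes this norm by $o(r)$. Lemma 6 gives $[Z-M]_q\le1/4+o(1)$.

*If the scale is not heavy, $M^\circ$ is feasible with slack.* Only the second constraint needs checking. The singular values of $M^\circ$ are $(1+o(1))\sigma_k$, so those below $\lambda'$ sum to at most $\delta r/8$. Let $U_s\Sigma_sV_s^T$ be the rest of its SVD. Then
$$\|P^\perp U_s\Sigma_s\|_F=\|P^\perp M^\circ V_s\|_F\le(\lambda+C_0)\sqrt r,$$
and likewise on the right. Hence $\|P^\perp U_s\Sigma_sV_s^TQ^\perp\|_*\le(\lambda+C_0)^2r/\lambda'=\delta r/8$. ∎

## 5. Boosting

Fix $\alpha\in(2,3)$. An *oracle* is any rule that, given a sample of rate $\alpha$, the matrix $M$ and private randomness, returns $X$ with $[M-X]_q\le1$. A *procedure* may call the oracle a bounded number of times, on subsamples drawn without looking at the entries. Apart from these calls it takes $O(n^C)$ operations and a bounded number of applications of Lemma 3.

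Call a constant $\tau>0$ *attainable* if the following holds for all $\alpha'>\alpha$ and $\eta>0$. There are a constant $\beta$ and a procedure using a sample of rate $\alpha'$ that, for every oracle, returns with probability at least $1-\eta-o(1)$ a triple $(\mathcal I,\mathcal J,X)$ with
$$|\mathcal I|,|\mathcal J|\ge(1-\eta)n,\qquad[(M-X)_{\mathcal I\times\mathcal J}]_2\le\tau+\eta,\qquad[(M-X)_{\mathcal I\times\mathcal J}]_4\le\beta .$$
We call $\eta$ the tolerance. By Lemmas 3 and 4, some absolute constant is attainable.

**Theorem 8 (boosting).** If $\tau$ is attainable, then so is $\tau\sqrt{2/\alpha}$.

The resampled residual will act as noise of strength $\theta=\tau/\sqrt\alpha$. In such noise, each of the $2r$ singular vectors can be located with squared error $\theta^2$, after weighting by its singular value. This explains the factor $2/\alpha$. The difficulty is that the residuals depend on the sample in an unknown way.

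### 5.1 Construction

Let $\alpha',\eta$ be given. Choose $\alpha<\alpha_1<\alpha_2<\alpha'$, and put $\theta=\tau/\sqrt\alpha$ and $\theta_1=\theta+\eta/5$. Draw a main sample of rate $\alpha_2$ and two further samples $\Omega',\Omega''$ of rate $(\alpha'-\alpha_2)/2$, all independent.

Run the procedure for $\tau$ on the main sample with tolerance $\eta/4$. This *reference run* gives $(\mathcal I_0,\mathcal J_0,X_0)$, with constant $\beta_0$.

We will choose constants in the order
$$h_0,\ \delta,\ L,\ K,\ \eta_1,\ h .$$
The constants $\delta,\eta_1$ are small and the others are large, each in terms of the earlier ones. This $\delta$ is unrelated to that of Section 4. The symbol $C'$ denotes constants that do not depend on $h$.

Boldface denotes the symmetric dilation $\mathbf Z=\begin{pmatrix}0&Z\\Z^T&0\end{pmatrix}$. Its $2n$ indices are called vertices, and they form two sides. The columns of
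$$\Phi=\frac1{\sqrt2}\begin{pmatrix}U&U\\V&-V\end{pmatrix}$$
are eigenvectors of $\mathbf M$ with eigenvalues $\pm\sigma_k$.

From the main sample draw $K$ independent *blocks*, with indicators $\omega_1,\dots,\omega_K$ and probability $p_0=\alpha_2r/(Kn)$. Take $K$ so large that $\alpha_2(K-L)/K>\alpha_1$. For every ordered tuple $k=(k_1,\dots,k_L)$ of distinct labels, do the following. The dependence on $k$ is suppressed.

**Estimate.** Run the procedure for $\tau$ at rate $\alpha_1$ and tolerance $\eta_1$, using only the blocks *outside* $k$. It returns $(\mathcal I,\mathcal J,X)$. Put $E=(M-X)_{\mathcal I\times\mathcal J}$ and $E_h=\operatorname{clip}_hE$.

**Equalize variances.** Put $s_y^2=n^{-1}\sum_x((\mathbf E_h)_{xy}/\rho)^2$. By Bernstein's inequality, $\Omega'$ yields whp estimates with $\max(s_y,\eta_1)\le\hat s_y\le s_y+2\eta_1$ for all $y$.

Retain the vertices in $\mathcal I\sqcup\mathcal J$ with $\hat s_y\le1/\eta_1$, and let $R$ be the coordinate projector onto them. Only $O_\tau(\eta_1n)$ vertices are dropped. Let $D$ be diagonal and zero on dropped vertices. On the retained vertices of each side, let $D_y$ be proportional to $1/\hat s_y$, normalized to have mean one over that whole side. Cauchy–Schwarz bounds the normalizing constant by $\tau+O_\tau(\eta_1)$. Thus, for retained $y$,
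$$s_yD_y\le\tau+O_\tau(\eta_1),\qquad\eta_1^2\le D_y\le C'.\tag{7}$$

**Resample the residual.** For $1\le a\le L$, compute
$$Y_a=R\big(\mathbf X+p_0^{-1}\boldsymbol\omega_{k_a}\circ\mathbf E_h\big)D .$$
Then $Y_a=\bar Y+N_a$, where
$$\bar Y=R\mathbf MD+\Xi,\qquad\Xi=R(\mathbf E_h-\mathbf E)D,\qquad N_a=R\big((\boldsymbol\omega_{k_a}/p_0-1)\circ\mathbf E_h\big)D .$$

After all tuples have been processed, let $F=\operatorname{avg}_kY_1\cdots Y_L$. Let $\Pi$ project onto the span of:

1. the coordinate vectors of all vertices dropped for some tuple;
2. the top $\lceil n^{2/3}\rceil$ left singular vectors of $Y_1\cdots Y_a$, for every tuple and every $a\le L$;
3. the top $\lceil\delta n\rceil$ left singular vectors of $F$.

For small $\eta_1$, the estimates for all tuples succeed with probability at least $1-\eta/4-o(1)$, and then $\operatorname{rank}\Pi\le2\delta n$. We will show that on this event, whp,
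$$\|\Pi^\perp\mathbf M\|_F\le(\sqrt2\,\theta+\eta/2)\sqrt r.\tag{8}$$

### 5.2 The noise words are orthogonal

For the analysis, set $N_a=0$ if the estimate or the weights for its tuple fail. That event does not involve the blocks in the tuple.

Conditionally on everything outside those blocks, the $N_a$ are independent and centered, with entries $O(r^{-1/2})$. By [1] and the bound $s_y\le1/\eta_1$, we have $\|N_a\|\le C'$ whp. By (7), if $\eta_1$ is small, every column variance sum is at most
$$(K/\alpha_2)s_y^2D_y^2\le(K-L)\theta^2.\tag{9}$$
Put $\Psi_a=\operatorname{avg}_kN_1\cdots N_a$ and $\Psi_0=I$.

**Lemma 9.** For deterministic bounded diagonal matrices $G_0,\dots,G_L$, whp
$$\Big\|\sum_{a=0}^L\Psi_a\Phi G_a\Big\|_F^2\le\sum_a\theta^{2a}\|G_a\|_F^2+o(r),\qquad\|\Psi_L\|_F^2\le2n\theta^{2L}+o(n).$$

*Proof.* Condition on typical $U,V$. Consider a product $\mathcal N=N_1\cdots N_a$ from one tuple and a product $\mathcal N'=N_1'\cdots N_b'$ from a possibly different tuple. Let $w,w'$ be their label words.

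**Step 1: one word.** For fixed $Z$ of bounded operator norm, (9) gives $\mathbb E\|N_aZ\|_F^2\le(K-L)\theta^2\|Z\|_F^2$. The norm $\|N_aZ\|_F$ is a convex $O(r^{-1/2})$-Lipschitz function of the indicators, so its variance is $O(1/r)$. Iterating gives, whp,
$$\|\mathcal NZ\|_F\le((K-L)\theta^2)^{a/2}\|Z\|_F+o(1).\tag{10}$$

**Step 2: for every deterministic $\Gamma$ and every vertex $x$,**
$$\mathbb E\,(\mathcal N\Gamma\mathcal N'^T)_{xx}^2=O\big(\max_{y,z}\Gamma_{yz}^2\big).\tag{11}$$

Let $\xi_{l,e}=(\omega_{l,e}-p_0)/\sqrt{p_0(1-p_0)}$. The products $\xi^S$ over sets $S$ of these variables are orthonormal. Also $\xi^2=1+\varkappa\xi$ with $\varkappa\ge0$.

Row $x$ of $\mathcal N$ has the form
$$n^{-a/2}\sum_\gamma c_\gamma\,\xi^\gamma e_{\operatorname{end}(\gamma)}^T .$$
Here $\gamma$ ranges over walks of length $a$ from $x$ in the complete bipartite graph, and $\xi^\gamma$ is the product of the variables along $\gamma$, labelled by $w$. The coefficients $c_\gamma$ are $O(1)$ and do not depend on the blocks in $w$.

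Expand $n^{-a}\xi^{\gamma_1}\xi^{\gamma_2}=\sum_S\mu(\gamma_1,\gamma_2,S)\xi^S$. All coefficients are nonnegative. With $\mu(S)=\sum_{\gamma_1,\gamma_2}\mu(\gamma_1,\gamma_2,S)$,
$$\sum_S\mu(S)^2=\mathbb E\Big(n^{-a/2}\sum_\gamma\xi^\gamma\Big)^4\le4^a .$$
Indeed, each further independent block multiplies the fourth-moment bound by at most $3+\mathbb E\xi^4/n\le4$. Define $\mu'$ likewise for $w'$.

Now condition on all randomness except the blocks in $w$ or $w'$. Write $S=S_0\cup S_1$, where $S_0$ lies in the shared blocks and $S_1$ in the blocks belonging only to $w$. Split $S'$ likewise.

The function $f=c_{\gamma_1}c_{\gamma_2}$ depends only on the blocks that belong to $w'$ and not to $w$. The symmetric statement holds for $f'=c'_{\gamma_1'}c'_{\gamma_2'}$. In terms of Fourier coefficients,
$$\mathbb E[f\xi^Sf'\xi^{S'}]=1_{S_0=S_0'}\,\hat f(S_1')\,\hat f'(S_1).$$
Put $\phi(S,S_1')=\sum_{\gamma_1,\gamma_2}\mu(\gamma_1,\gamma_2,S)|\hat f(S_1')|$, and define $\phi'$ symmetrically. By Parseval and Minkowski, $\sum_{S_1'}\phi(S,S_1')^2=O(\mu(S)^2)$. The conditional second moment in (11) is at most
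$$\max\Gamma_{yz}^2\sum_{S,S':\,S_0=S_0'}\phi(S,S_1')\,\phi'(S',S_1).$$
Each pair in this sum is determined by $(S,S_1')$, and also by $(S',S_1)$. Cauchy–Schwarz proves (11).

**Step 3: if $w\ne w'$ and $\Delta$ is deterministic, bounded and diagonal, then whp**
$$\operatorname{tr}(\mathcal N\Delta\mathcal N'^T)=o(n).\tag{12}$$

*Suppose first that $w,w'$ have the same set of labels.* All coefficients are then independent of the variables involved. Expand the second moment of the $(x,x)$ entry into four walks from $x$, forming two pairs with common endpoints.

In a nonzero term every labelled edge occurs at least twice. A pattern with $m\le2a$ distinct labelled edges and $v\le m$ vertices other than $x$ contributes
$$O(n^{v-2a}p_0^{m-2a})=O(n^{v-m}).$$
If $v=m$, the labelled edges form a tree. No single walk repeats a label, so two walks with the same endpoints must coincide. This would force $w=w'$. Hence $v<m$, and the second moment is $O(1/n)$.

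*Otherwise some label $l$ occurs exactly once.* Write the trace as $\langle N,B\rangle$, where $N$ is the factor with that label and $B$ is the product of the other factors, with $\|B\|=O(1)$.

Every factor $N_a$ differs, by $O(\sqrt r)$ in Frobenius norm, from a matrix with entries $O(r^{-1/2})$ supported on its own block. So it suffices to show $\sum_e\boldsymbol\omega_{l,e}|B_e|=o(n\sqrt r)$.

Fix $\zeta>0$ and condition on the other blocks, which have $O(nr)$ elements. The description of the factors just given, together with their bounded operator norms, places every possible $B$ within Frobenius distance $\zeta\sqrt n$ of a net of size $e^{O_\zeta(nr)}$. This net does not depend on block $l$, although $B$ may.

A net point $B_0$ has $\|B_0\|_F^2=O(n)$. It therefore has $O(nr/\zeta^2)$ entries exceeding $\zeta/\sqrt r$. Block $l$ contains more than $\zeta^2nr$ of them with probability at most
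$$2^{O(nr/\zeta^2)}p_0^{\zeta^2nr/2}.$$
Since $p_0\to0$, whp this happens for no net point. Cauchy–Schwarz, applied to the large entries and to $B-B_0$, gives $\sum_e\boldsymbol\omega_{l,e}|B_e|=O(\zeta n\sqrt r)$. As $\zeta$ is arbitrary, (12) follows.

**Step 4: conclusion.** By Lemma 2(a,c), the matrix $\Gamma=\Phi G_aG_b\Phi^T$ has diagonal entries $O(r/n)$ and off-diagonal entries $o(r/n)$. Apply (12) to its rescaled diagonal and (11) to the rest. For $w\ne w'$ this gives
$$\langle\mathcal N\Phi G_a,\mathcal N'\Phi G_b\rangle=o(r).$$
Also $\langle\mathcal N,\mathcal N'\rangle=o(n)$, by (12).

Two independently chosen tuples have the same prefix of length $a$ with probability at most $(K-L)^{-a}$. For those pairs use (10) and Cauchy–Schwarz. There are boundedly many pairs, and summing over them proves both bounds. ∎

### 5.3 Proof of (8)

By (1), $\|\Xi\|_F\le C'\sqrt r/h$. So $\bar Y$ is within $o(1)$ in operator norm of a matrix of rank $O(r\log n)$. Consequently $Y_1\cdots Y_a$ equals $N_1\cdots N_a$, up to a matrix of rank $O(r\log n)=o(n^{2/3})$ and a matrix of norm $o(1)$. The definition of $\Pi$ and Lemma 9 give
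$$\|\Pi^\perp Y_1\cdots Y_a\|\le C',\qquad\|\Pi^\perp F\|\le2\theta^L/\sqrt\delta.\tag{13}$$
These bounds hold however large $\|M\|$ is.

Let $\Phi_+$ consist of the $m$ columns of $\Phi$ whose eigenvalues exceed $\theta_1$ in absolute value, and let $\Lambda$ be the diagonal matrix of those eigenvalues. For each tuple define
$$W_b=\sum_{a=b}^LN_{b+1}\cdots N_a\Phi_+\Lambda^{1-a}\qquad(0\le b\le L).$$
For $b\ge1$ we have $W_{b-1}=\Phi_+\Lambda^{2-b}+N_bW_b$ and $\|W_b\|\le C'$.

Put $e_b=\Phi^T(DW_b-\Phi_+\Lambda^{1-b})$. Since $D$ has mean one on each side, Lemma 2(b) gives $\|\Phi^TD\Phi-I\|_F\le C'$. For $b<L$, conditioning on everything except block $k_{b+1}$ gives
$$\mathbb E\|\Phi^TDN_{b+1}W_{b+1}\|_F^2=O(r^2/n)=o(1).$$
Hence $\|e_b\|_F\le C'$ whp.

By (2) and (7), $\Phi^TD\Phi\succeq\eta_1^2I/2$. So $Q_b=\Phi(\Phi^TD\Phi)^{-1}e_b$ also has $\|Q_b\|_F\le C'$. Using $\mathbf M=\mathbf M\Phi\Phi^T$,
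$$Y_bW_b-RW_{b-1}=R\mathbf M\Phi e_b+\Xi W_b=(Y_b-N_b)Q_b+\Xi(W_b-Q_b).$$
Multiply on the left by $\Pi^\perp Y_1\cdots Y_{b-1}$, which is unchanged by right multiplication by $R$. Sum over $b$ and apply (13):
$$\|\Pi^\perp(Y_1\cdots Y_L\Phi_+\Lambda^{1-L}-W_0)\|_F\le C'(1+\sqrt r/h).$$

Average over tuples, and put $\bar W=\sum_{a=0}^L\Psi_a\Phi_+\Lambda^{1-a}$. Then
$$\|\Pi^\perp\bar W\|_F\le2\delta^{-1/2}\theta^L\theta_1^{1-L}\sqrt{2r}+C'(1+\sqrt r/h)\le\eta\sqrt r/10,$$
by the choices of $L$ and $h$.

Finally we shrink $\bar W$. For an eigenvalue $\lambda$ of $\Lambda$, put $x=\theta^2/\lambda^2<1$. Then
$$\lambda^2x^2+(1-x)^2\sum_{a\ge1}\theta^{2a}\lambda^{2-2a}=\theta^2 .$$
In $\Phi_+\Lambda-\bar W(I-\theta^2\Lambda^{-2})$, the coefficient of $\Psi_0\Phi_+$ is $\theta^2\Lambda^{-1}$, and all coefficients are bounded. Lemma 9 therefore gives
$$\|\Phi_+\Lambda-\bar W(I-\theta^2\Lambda^{-2})\|_F^2\le m\theta^2+o(r).$$
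The other eigenvectors contribute at most $(2r-m)\theta_1^2$ to $\|\Pi^\perp\mathbf M\|_F^2$. Hence $\|\Pi^\perp\mathbf M\|_F\le(\sqrt2\,\theta_1+\eta/5)\sqrt r$, which implies (8).

### 5.4 Fitting inside the subspace

**Lemma 10.** Let $\omega$ be a sample of fixed rate, with probability $p$, and let $k$ be a fixed positive fraction of $n$. For deterministic projectors $P,Q$ of rank at most $k$ and a deterministic $E$ with $|E_{ij}|\le1$,
$$\mathbb E\|P((\omega-p)\circ E)Q\|\le C\sqrt{pk}\quad\text{for large }n.$$

*Proof.* Let the entries of $Z$ be independent differences of two independent Poisson$(p)$ variables. Since $\Pr(Z_{ij}\ne0)\ge p$, symmetrization and contraction bound the left side by $2\mathbb E\|PZQ\|$.

The odd cumulants of $Z_{ij}$ vanish, and the even ones equal $2p$. Expand $\mathbb E\operatorname{tr}(PZQZ^T)^m$ in cumulants. A partition of the $2m$ positions into even parts contributes a positive weight times two graph sums, in the sense of [16]. The vertices of each graph are the parts, and each vertex carries a freely summed index. The edges carry entries of $P$ in one graph and of $Q$ in the other.

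All degrees are even, so each component has an Euler circuit. Along it, the component's sum can be written as $\mathbb E\operatorname{tr}(PD_1PD_2\cdots PD_s)$. Here the $D_i$ are random diagonal sign matrices that force repeated visits to a vertex to have equal indices. The sum is therefore at most $k$ in absolute value. It equals $k$ for a coordinate projector of rank $k$. Hence
$$\mathbb E\|PZQ\|^{2m}\le k\,\mathbb E\|Z_{k\times k}\|^{2m}.$$

Take $m=\lfloor\log k\rfloor$ and apply [18]. The squared length of a row is at most $\max_j|Z_{ij}|\sum_j|Z_{ij}|$. In $L^{2m}$ the sum is at most $C(pk+m)\le Cpk$. The maximum is at most $C$ in $L^{2m}$, because $\Pr(|Z_{ij}|\ge s)\le n^{-s/3}$ for integers $s\ge1$. ∎

*End of the proof of Theorem 8.* Let $M_0=M_{\mathcal I_0\times\mathcal J_0}$, restrict $X_0$ to the same rectangle, and put $E_0=M_0-X_0$. Let $P,Q$ project onto the restrictions of the range of $\Pi$ to $\mathcal I_0$ and $\mathcal J_0$, respectively.

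We have $\|\mathbf M-\Pi\mathbf M\Pi\|_F^2\le2\|\Pi^\perp\mathbf M\|_F^2$. By symmetry, the upper right block carries at most half of the left side. So (8) gives
$$[M_0-PM_0Q]_2\le\sqrt2\,\theta+\eta/2 .$$

Use the untouched sample $\Omega''$, of probability $p''$, to form
$$Y=P\big(X_0+\omega''\circ\operatorname{clip}_{h_0}(E_0)/p''\big)Q .$$
This is $PM_0Q$ plus a bias and a centered noise $N''$. By (1), the bias has $[\,\cdot\,]_2$ norm at most $\beta_0^2/h_0$. By Lemma 10, $\mathbb E\|N''\|\le Ch_0\sqrt{\delta/(\alpha'-\alpha_2)}$.

Let $Z$ be a best rank-$r$ approximation of $Y$. Optimality gives $\|Z-PM_0Q\|_F^2\le2\langle Y-PM_0Q,Z-PM_0Q\rangle$, and so
$$[Z-PM_0Q]_2\le2\beta_0^2/h_0+3\|N''\|.$$
Return $\mathcal I_0,\mathcal J_0$ and $X'=X_0+\operatorname{clip}_{h_0}(Z-X_0)$. Then $[M_0-X']_4\le\beta_0+h_0$, and
$$[M_0-X']_2\le\sqrt2\,\theta+\eta/2+3\beta_0^2/h_0+3\|N''\|.$$
Choose $h_0$ so that the third term is at most $\eta/4$. Then choose $\delta$ so that the last term is at most $\eta/4$ with probability at least $1-\eta/4$. Neither choice involves $L,K,\eta_1$ or $h$. The total failure probability is at most $3\eta/4+o(1)$. ∎

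**Corollary 11 (heavy step).** For all $\alpha'>\alpha$ and $\eta>0$, there is a procedure of rate $\alpha'$ that, for every oracle, returns $X$ with $[M-X]_q\le1/2$ with probability at least $1-\eta-o(1)$.

*Proof.* Since $\alpha>2$, boundedly many applications of Theorem 8 show that $1/8$ is attainable. Use the resulting estimate, with a small tolerance $\eta'\le\eta$, on its rectangle. Outside the rectangle use $X^\sharp$, obtained from one more oracle call. By Lemma 3 and Hölder's inequality, the error outside is at most $C_0(2\eta')^{1/4}+o(1)$. ∎

## 6. Proof of Theorem 1

**The initial scale.** From $\nu(U),\nu(V)\le C$ and Minkowski's inequality, $[M]_4\le C[M]_2$. Chebyshev's inequality then gives $\|P_\Omega M\|_F^2=(1+o(1))p\|M\|_F^2$ whp.

Let $\tau_0$ be the least power of two that is at least $2\|P_\Omega M\|_F/\sqrt{pr}$. Whp $\tau_0$ is one of at most two deterministic values, each satisfying $[M]_q\le\tau_0\le5[M]_2$.

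**Algorithms with a list of heavy scales.** Fix rates $\alpha_0<\alpha_1<\dots<\alpha_H=2+\varepsilon$. Consider a deterministic value of $\tau_0$ and a deterministic list of heavy scales $\tau_1>\dots>\tau_j$, all at most $\tau_0$. We define an algorithm $\mathcal A_j$ of rate $\alpha_j$.

- $\mathcal A_0$ starts from $X=0$ at scale $\tau_0$ and repeats the light step.
- For $j\ge1$, $\mathcal A_j$ applies Corollary 11, rescaled by $\tau_j$. It answers each oracle call by running $\mathcal A_{j-1}$ down to scale $\tau_j$. It then repeats the light step from scale $\tau_j/2$, on one fixed subsample of rate $\alpha_0$.
- If a light step halts at any depth of the recursion, the whole run halts and reports that scale.

Call a run *correct* if every estimate it outputs at a scale $\tau$ has $[M-X]_q\le\tau$, and any scale it reports is heavy and not on its list. We claim that for every $\eta>0$ the parameters can be chosen so that $\mathcal A_j$ is correct with probability at least $1-\eta-o(1)$.

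For $j=0$ this is Proposition 7. For the induction step, apply Corollary 11 with failure probability $\eta/2$, and let $N_0$ be its number of oracle calls. Choose $\mathcal A_{j-1}$ with failure probability $\eta/(2N_0)$.

Define an oracle that returns the output of $\mathcal A_{j-1}$ when that output exists and is accurate, and returns $M$ otherwise. If all $N_0$ inner runs are correct, then either one of them reports a new heavy scale, or the actual computation coincides with the computation using this oracle. Proposition 7 covers all subsequent light steps simultaneously. This proves the claim.

**The final algorithm.** Start with the empty list. Whenever a run reports a scale, add it to the list and restart.

There are at most $2^{H+1}$ deterministic choices of $\tau_0$ and a list of heavy scales. Take $\eta=\varepsilon2^{-H-2}$. With probability at least $1-\varepsilon/2-o(1)$, the runs for all these choices are correct. On this event there are at most $H$ restarts, and the last run continues forever.

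Let $X_t$ be the first estimate output at a scale at most $2^{-t}\tau_0/n$. Since $\|E\|_F\le\sqrt{nr}\,[E]_q$ and $\tau_0\le5\|M\|_F/\sqrt r$, for large $n$ we have
$$\|X_t-M\|_F\le2^{-t}\|M\|_F\quad\text{for all }t.$$
Computing $X_t$ takes a number of recursive calls bounded in terms of $\varepsilon$, each with $O(t+\log n)$ light steps. The total cost is $C_\varepsilon(nt)^C$. ∎
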